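\documentclass[11pt, leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumerate, esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\Rm}{\R^m}
\newcommand{\Rmn}{\R^{m\times n}}
\newcommand{\GL}{\R^{n\times n}_+}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ssubset}{\subset\!\subset}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diff}{Diff}
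\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Smooth approximation of Sobolev maps with integrable minors and applications to the Lavrentiev phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider maps in $W^{1,p}$ whose minors have prescribed integrability exponents, as in Ball's existence theory for polyconvex energies.
These maps do not form a vector space, and the estimates for convolutions do not retain the integrability of the minors.
We prove that smooth maps are nevertheless strongly dense, for all finite exponents of the minors, as soon as $p$ exceeds the dimension $n$ of the domain.
Lipschitz boundary values can be preserved, so the corresponding energies have no Lavrentiev gap.
The proof uses only changes of the independent variable: energy that concentrates on a small set can be lowered by crumpling the domain.
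It also gives higher integrability of minimizers, with no convexity assumption and no restriction on the gap between the growth exponents.
Density can fail for $p<n$, even in the absence of cavitation.
\end{abstract}

\section{Introduction}

The stored energy of an elastic body responds separately to changes of length, area and volume.
For a deformation $u:\Om\to\R^3$, the simplest functional with this feature is
\begin{equation}\label{eq:model}
 \int_\Om \left( |Du|^p+|\cof Du|^q+|\det Du|^r \right) \dd x .
\end{equation}
Since the work of Ball \cite{Ball77}, such energies have been minimized in classes like
\[
 \A_{p,q}(\Om):=\left\{ u\in W^{1,p}(\Om,\Rn) : \, \cof Du\in L^q \right\},
\]
whose fine properties were studied in \cite{Sverak88,MuQiYa94}.
Spaces defined by the integrability of minors are also the basis of the theory of Cartesian maps of Giaquinta, Modica and Sou\v{c}ek \cite{GiMoSo89,GiMoSo98}, and of the variational treatment of the Skyrme model \cite{EsMu92}.

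A basic question about these classes is whether smooth maps are dense in them.
Given $u\in\A_{p,q}(\Om)$, one asks for smooth $u_j$ with $u_j\to u$ in $W^{1,p}$ and $\cof Du_j\to\cof Du$ in $L^q$.
When $(n-1)q\leq p$, convolution gives the answer.
For larger $q$ the integrability of the cofactor is due to cancellations, which averages of translates of $u$ need not inherit.
The same objection applies to cut-off functions and to Lipschitz truncation.
If density failed, the minimum of \eqref{eq:model} could lie below its infimum over smooth maps; this is the \emph{Lavrentiev phenomenon}.

Mal\'y \cite{Maly91} proved that a map in the weak closure of the smooth maps, all minors being measured in $L^p$, can be approximated strongly with any smaller exponent.
He also found a Cartesian map outside that weak closure.
Haj{\l}asz \cite{Hajlasz95} studied weak approximation of the minors in Ball's classes.
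For autonomous integrands, the Lavrentiev phenomenon has been excluded in one variable \cite{AlSe94}, for scalar functions \cite{Bousquet23} and under convexity \cite{KoRuSc25}.
The recent solution of the Ball--Evans problem in dimension three \cite{OpenAI26} approximates homeomorphisms by diffeomorphisms in the norm of $W^{1,p}$, which controls the cofactor only in $L^{p/2}$.
To our knowledge, density in $\A_{p,q}$ has remained open even for $n=3$, $p>3$ and $q>p/2$, where all maps are H\"older continuous.

We solve the problem for all $p>n$, for targets of any dimension and for all the minors at once.
Denote by $M_k(F)$ the matrix of $k\times k$ minors of $F$.
If $u\in W^{1,p}(\Om,\Rm)$ and $M_k(Du)\in L^{p_k}$, with arbitrary $p_k\in[1,\infty)$, we find smooth $u_j$ such that
\[
 u_j\to u \ \text{ in } W^{1,p} \qquad\text{and}\qquad M_k(Du_j)\to M_k(Du) \ \text{ in } L^{p_k} \quad\text{for every } k
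\]
(Theorem \ref{th:minors}).
The argument covers every continuous, $p$-coercive density $W(u,Du)$ that satisfies
\begin{equation}\label{eq:Wintro}
 W(y,FG)\leq C \max\{|G|^p,|G|^s\}\, W(y,F) \qquad\text{when } \det G>0 ,
\end{equation}
for some $n<p\leq s<\infty$.
For these energies there is no Lavrentiev gap (Corollary \ref{co:Lavrentiev}), and the energy density of a minimizer is locally integrable to a power greater than one (Theorem \ref{th:higher}).
The latter fact is due to Giaquinta and Giusti \cite{GiGi82} under standard growth; here $s/p$ is arbitrary.

The hypothesis $p>n$ cannot be replaced with a smaller threshold.
In dimension four, density fails in $\A_{p,q}$ for $3\leq p<4$ and all large $q$ (Proposition \ref{pr:Hopf}).
We do not decide the endpoint $p=n$, nor the case $n=3$, $p=q=2$ of the Skyrme model.
Condition \eqref{eq:Wintro} also excludes finite densities that blow up as $\det F\to0$.

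Our starting point is the construction of recovery sequences by Mora-Corral and Oliva \cite{MoOl19}, which builds on that of Conti and Dolzmann \cite{CoDo15}.
They change $u$ inside a ball into $u\circ\Phi$, where $\Phi$ maps the ball onto itself, and they choose the centre of the ball by averaging.
Under this operation the minors are multiplied, so their cancellations survive, and the image of $u$ stays the same.
In those works the ball is placed where $u$ is almost affine, and $\Phi$ creates microstructure.
We apply the operation where the energy of $u$ is most concentrated, and use $\Phi$ to remove the concentration.

By \eqref{eq:Wintro}, dilating a piece of the domain by a large factor $A$ multiplies its energy by at most $CA^{n-p}$, which is small.
An isolated ball can simply be dilated.
A thin layer must also be crumpled, since otherwise it has no room to grow in the tangential directions.
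This is the reason why a membrane does not resist compression \cite{Pipkin86,LeRa95}, and we realize it by successive corrugations, in the manner of Nash \cite{Nash54}.

In general the energy concentrates gradually, over many scales, and no layers are visible.
As a substitute we use a function of small amplitude whose gradient is close to a fixed unit vector on most of the energy.
Such \emph{width functions} come from the differentiability theory of null sets and singular measures \cite{AlCsPr05,AlMa16,DeRi16}.
We need a quantitative version, which we obtain from a stopping time and a law of large numbers.
If the energy cannot be lowered much by inner composition, it admits no width function, and this forces a Carleson estimate of the kind that characterizes $A_\infty$ weights \cite{FeKePi91,Buckley93}.
Higher integrability follows.

To pass from minimizers to arbitrary maps we use Ekeland's principle, whose combination with reverse H\"older inequalities goes back to Marcellini and Sbordone \cite{MaSb83}.
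The powers of $W$ again satisfy a condition of the form \eqref{eq:Wintro}, so the gain can be repeated.
After finitely many steps the map lies in $W^{1,s}$ and can be mollified.

Section \ref{se:notation} fixes the notation.
Section \ref{se:stable} introduces the energy densities and reduces minimality to a property of a weight.
The crumpling is built in Section \ref{se:crumpling}, and the Carleson estimate, which is the main step, is proved in Section \ref{se:Carleson}.
Section \ref{se:tools} quotes the results from harmonic analysis needed in Section \ref{se:higher} to obtain higher integrability.
Section \ref{se:sequence} carries out the iteration.
The density theorems and the counterexample are in Section \ref{se:density}.

\section{General notation}\label{se:notation}

Throughout, $n\geq2$ and $m\geq1$ are integers and $\Om\subset\Rn$ is bounded and open.
Except in the examples that close Section \ref{se:density}, we assume
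\[
 n<p\leq s<\infty .
\]
Maps in $W^{1,p}$ are identified with their continuous representatives.
The notation $U\ssubset\Om$ means that $\bar U$ is a compact subset of $\Om$, and $\chi_E$ is the characteristic function of $E$.

Vectors carry the Euclidean norm and matrices the operator norm.
We write $I_n$ for the identity matrix, $e_1,\dots,e_n$ for the canonical basis and $\GL$ for the matrices with positive determinant.
The segment from $0$ to $\xi\in\Rn$ is $[0,\xi]$.
By the Cauchy--Binet formula,
\begin{equation}\label{eq:Binet}
 |M_k(FG)|\leq |M_k(F)|\,|G|^k , \qquad F\in\Rmn, \quad G\in\R^{n\times n}.
\end{equation}

Balls are open, and $B_1:=B(0,1)$.
Cubes are half-open, with sides parallel to the axes.
A cube $Q$ has side length $\ell(Q)$, and $\lambda Q$ is the concentric cube with side $\lambda\ell(Q)$.
The family $\D(Q)$ consists of $Q$ and all cubes obtained from it by repeated bisection of the sides.

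We fix a nonnegative $\rho\in C_c^\infty(B_1)$ with $\rho(0)>0$ and integral one, and put $\rho_t:=t^{-n}\rho(\cdot/t)$.
Averages are denoted by $\fint$.
In Sections \ref{se:tools} and \ref{se:higher}, the constants implicit in $\lesssim$ depend only on $n,p,s$ and the number $K$ of Definition \ref{de:stable}.

For a ball $B$, we let $\Diff_c(B)$ be the set of $\psi\in\id+C^1_c(B,\Rn)$ with $\det D\psi>0$ everywhere.
Such a $\psi$ is a proper local diffeomorphism of $\Rn$, hence a diffeomorphism.
It maps $B$ onto $B$, and $\psi^{-1}\in\Diff_c(B)$.

\section{Energy densities and stable weights}\label{se:stable}

This section isolates the only consequence of minimality that we will use.
The energy densities are as follows.

\begin{enumerate}
\item[(W)] $W:\Rm\times\Rmn\to[0,\infty]$ is Borel, and there is $C_0\geq1$ such that for all $y\in\Rm$, $F\in\Rmn$ and $G\in\GL$,
\[
 |F|^p\leq C_0\, W(y,F), \qquad W(y,FG)\leq C_0\max\{|G|^p,|G|^s\}\,W(y,F).
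\]
\end{enumerate}
For measurable $E\subset\Om$ we set
\[
 I(u,E):=\int_E W(u,Du)\dd x .
\]
By \eqref{eq:Binet}, the sum of $|F|^p$ and of terms $|M_k(F)|^{p_k}$ with $p\leq kp_k\leq s$ satisfies (W).
No regularity in $y$ is required, so $W$ may depend on a field given in the deformed configuration, as in \cite{MoOl19}.
Infinite values allow for constraints on the image of $u$, on the rank of $Du$ or on the sign of $\det Du$.

The cost of a change of variables is measured by the continuous function
\[
 h(G):=\max\{|G^{-1}|^p,|G^{-1}|^s\}\det G , \qquad G\in\GL ,
\]
which is invariant under left and right multiplication by rotations.

\begin{definition}\label{de:stable}
Let $K\geq1$.
A nonnegative $w\in L^1(\Om)$ is $K$-stable in $\Om$ if
\[
 \int_B w\dd x\leq K\int_B h(D\psi)\,w\dd x
\]
for every ball $B\ssubset\Om$ and every $\psi\in\Diff_c(B)$.
\end{definition}

This notion is unaffected by translations and dilations of the domain, and by multiplication of $w$ by a positive constant.

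\begin{lemma}\label{le:stable}
\begin{enumerate}[a)]
\item Nonnegative constants are $1$-stable.
\item If $w$ is $K$-stable in $\Om$ and $\Om'\ssubset\Om$ is open, then $\rho_\delta*w+\delta$ is $K$-stable in $\Om'$ for all small $\delta>0$.
\item Let $W$ satisfy (W), let $K_0\geq1$ and $\Lambda\geq0$, and let $u\in W^{1,p}(\Om,\Rm)$ have $I(u,\Om)<\infty$.
Assume that
\begin{equation}\label{eq:quasimin}
 I(u,B)\leq K_0\,I(u\circ\Phi,B)+\Lambda|B| \quad\text{for all balls } B\ssubset\Om \text{ and } \Phi\in\Diff_c(B).
\end{equation}
Then $W(u,Du)+\Lambda$ is $2C_0K_0$-stable in $\Om$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi\in\Diff_c(B)$ and $\Phi:=\psi^{-1}$.
The average of $D\Phi$ over $B$ is $I_n$, so a change of variables and Jensen's inequality give
\begin{equation}\label{eq:Jensen}
 \int_B h(D\psi)\dd x\geq\int_B|D\Phi|^p\dd x\geq|B| .
\end{equation}
This is \emph{a)}.
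Part \emph{b)} follows from \emph{a)}, because the defining inequality is linear in $w$ and holds in $\Om'$ for small translates of $w$.
For \emph{c)}, the same change of variables and (W) yield
\[
 I(u\circ\Phi,B)=\int_B W\big(u,Du\,(D\psi)^{-1}\big)\det D\psi\dd x\leq C_0\int_B h(D\psi)\,W(u,Du)\dd x .
\]
Insert this in \eqref{eq:quasimin}, add $\Lambda|B|$ to both sides, and bound $2\Lambda|B|$ by means of \eqref{eq:Jensen}.
\end{proof}

\section{Crumpling of a ball}\label{se:crumpling}

By \eqref{eq:Jensen}, no diffeomorphism makes the average of $h$ small.
We show here that the average does become small if we are allowed to correct one column of the gradient.

Fix $A>1$.
For $G\in\GL$, let $\nu(G)$ be the unit vector orthogonal to $Ge_1,\dots,Ge_{n-1}$ with $\nu(G)\cdot Ge_n>0$.
Let $\hat G\in\GL$ be the matrix obtained from $G$ by replacing its last column with $A\nu(G)$.
The map $G\mapsto\hat G$ is smooth and depends only on the first $n-1$ columns.
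Put $H(G):=h(\hat G)$ and
\[
 V(G):=\inf\left\{ \fint_{B_1}H(G+D\phi)\dd x : \, \phi\in C^\infty_c(B_1,\Rn), \ \det(G+D\phi)>0 \text{ in } B_1 \right\}.
\]
Clearly $0\leq V\leq H$.
The next property is standard for quasiconvexifications; we check that its proof respects the constraint on the determinant.

\begin{lemma}\label{le:rankone}
Let $G_\pm\in\GL$ satisfy $G_+-G_-=b\otimes\eta$ with $b,\eta\in\Rn\setminus\{0\}$, and let $G=\lambda G_++(1-\lambda)G_-$ with $0<\lambda<1$.
Then $V(G)\leq\lambda V(G_+)+(1-\lambda)V(G_-)$.
\end{lemma}
\begin{proof}
The determinant is affine on the segment from $G_-$ to $G_+$, so this segment has a compact neighbourhood $\Sigma\subset\GL$.
Let $\delta>0$ be small.
Mollifying a sawtooth function, we find a smooth $1$-periodic $\theta$ with $-\lambda\leq\theta'\leq1-\lambda$, whose derivative equals $1-\lambda$ and $-\lambda$ on intervals of length $\lambda-\delta$ and $1-\lambda-\delta$, respectively.
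Take $\zeta\in C_c^\infty(B_1,[0,1])$ with $\zeta=1$ in $B(0,1-\delta)$, and let $\phi(x):=j^{-1}\zeta(x)\,\theta(jx\cdot\eta)\,b$.

For large $j$, the matrix $G+D\phi$ lies in $\Sigma$ everywhere.
It equals $G_\pm$ on open sets $U_\pm$ whose volume fractions in $B_1$ differ from $\lambda$ and $1-\lambda$ by $O(\delta)$.
Choose finitely many disjoint balls in $U_\pm$ that cover it up to measure $\delta$.
In each of them, add to $\phi$ a rescaled copy of a test function that attains $V(G_\pm)$ up to $\delta$.
The resulting function is admissible for $V(G)$.
As $H$ is bounded on $\Sigma$, we obtain the inequality up to an error $O(\delta)$, and we let $\delta\to0$.
\end{proof}

\begin{proposition}\label{pr:crumpling}
For each $\tau>0$ there exist $\vp\in\id+C_c^\infty(B_1,\Rn)$ and $a\in C_c^\infty(B_1,\Rn)$ such that
\[
 \det(D\vp+t\,a\otimes e_n)>0 \ \text{ in } \bar B_1 \text{ for all } t\in[0,1], \qquad \fint_{B_1}h(D\vp+a\otimes e_n)\dd x<\tau .
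\]
\end{proposition}
\begin{proof}
Since $p>n$, we can choose $A>1$ with $A^{n-p}<\tau$.
We claim that $V(I_n)\leq A^{n-p}$.

Let $G\in\GL$ and let $b$ be in the span of its first $n-1$ columns.
The line $t\mapsto G+t\,b\otimes e_n$ lies in $\GL$, and $H$ is constant on it.
On this line $V$ is bounded and, by Lemma \ref{le:rankone}, convex; so it is constant.
Thus $V(G)$ does not change when the last column of $G$ is replaced with its component along $\nu(G)$.

For $0\leq i\leq n-1$, let $\mathcal G_i$ be the set of $G\in\GL$ with mutually orthogonal columns such that $|Ge_k|=A$ for $k\leq i$ and $|Ge_k|=1$ for $i<k<n$.
Given $1\leq i\leq n-1$ and $G\in\mathcal G_{i-1}$, set
\[
 G_\pm:=G\pm\sqrt{A^2-1}\;\nu(G)\otimes e_i .
\]
As $\nu(G)$ is parallel to $Ge_n$, we have $\det G_\pm=\det G$.
The first $n-1$ columns of $G_\pm$ are still mutually orthogonal, and the $i$-th has length $A$.
By the previous paragraph, $V(G_\pm)\leq\sup_{\mathcal G_i}V$, and Lemma \ref{le:rankone} gives the same bound for $V(G)$.
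If $G\in\mathcal G_{n-1}$, then $\hat G$ is $A$ times a rotation, so $V(G)\leq H(G)=A^{n-p}$.
Since $I_n\in\mathcal G_0$, the claim follows.

Hence there is $\vp\in\id+C_c^\infty(B_1,\Rn)$ with $\det D\vp>0$ and $\fint_{B_1}H(D\vp)\dd x<\tau$.
Let $\tilde a:=A\nu(D\vp)-D\vp\,e_n$.
For $t\in[0,1]$,
\[
 \det(D\vp+t\,\tilde a\otimes e_n)=(1-t)\det D\vp+t\det\widehat{D\vp}>0 \quad\text{in } \bar B_1 ,
\]
so these matrices form a compact subset of $\GL$, on which $h$ is bounded.
It suffices to take $a:=\zeta\tilde a$, where $\zeta\in C_c^\infty(B_1,[0,1])$ equals one outside a set of sufficiently small measure.
\end{proof}

\section{Width functions and a Carleson estimate}\label{se:Carleson}

In this section $w$ is a positive $K$-stable weight in $\Om$, and $\mu$ is the measure $w\dd x$.
We first rule out width functions for $\mu$, and then show that too much oscillation of $w$ would produce one.

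\subsection{Averaging over balls}

A width function supplies the free column of Proposition \ref{pr:crumpling}.
That proposition controls $h$ only with respect to the Lebesgue measure, whereas we must integrate it against $\mu$.
As in \cite[Lemma 3.1]{CoDo15} and \cite{MoOl19}, we decouple the two factors by averaging over the position of the ball.

\begin{lemma}\label{le:width}
There is $\ve\in(0,1)$, depending only on $n,p,s,K$, with the following property.
Let $U\ssubset\Om$ be open, $d:=\dist(\cdot,\partial U)$, $\xi\in\mS^{n-1}$, and let $\omega\in C^1(U)$ satisfy
\[
 |\omega|\leq\ve\, d \quad\text{and}\quad \dist(\nabla\omega,[0,\xi])\leq\ve \quad\text{in } U .
\]
Then the set $E:=\{x\in U: |\nabla\omega(x)-\xi|>\ve\}$ satisfies $\mu(E)\geq\ve\,\mu(U)$.
\end{lemma}
\begin{proof}
Take $\vp$ and $a$ from Proposition \ref{pr:crumpling} with $\tau:=1/(12K)$.
After conjugation by a rotation, which changes none of the constants, its conclusion holds with $\xi$ in place of $e_n$.
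Write $g:=h(D\vp+a\otimes\xi)$ and
\[
 Z:=\{(z,r)\in U\times(0,\infty): \, 2r<d(z)<8r\}.
\]
Let $(z,r)\in Z$.
For $x\in B(z,r)$, put $y:=(x-z)/r$ and
\[
 \psi(x):=z+r\vp(y)+\omega(x)\,a(y),
\]
so that
\[
 D\psi(x)=D\vp(y)+a(y)\otimes\nabla\omega(x)+\frac{\omega(x)}{r}\,Da(y).
\]
In $B(z,r)$ we have $r<d<9r$, and hence $|\omega|/r\leq9\ve$.
Therefore $D\psi(x)$ lies within $C\ve$ of $D\vp(y)+t\,a(y)\otimes\xi$ for some $t\in[0,1]$, where $C$ depends only on $a$.
If $x\notin E$, we can take $t=1$.
The matrices $D\vp(y)+t\,a(y)\otimes\xi$ form a compact subset of $\GL$.
Consequently, there is $C_1$, depending only on $\vp$, $a$ and $h$, such that for $\ve$ small enough $\psi\in\Diff_c(B(z,r))$ and
\[
 h(D\psi(x))\leq g(y)+\tau+C_1\chi_E(x).
\]
Stability now gives
\begin{equation}\label{eq:oneball}
 \int_{B(z,r)}w\dd x\leq K\int_{B(z,r)}\left[ g\Big(\frac{x-z}{r}\Big)+\tau+C_1\chi_E(x) \right] w(x)\dd x .
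\end{equation}

We integrate \eqref{eq:oneball} over $Z$ with respect to $r^{-n-1}\dd z\dd r$.
For nonnegative measurable functions $f$ on $B_1$ and $k$ on $U$, we have
\[
 \log\frac73\int_{B_1}\!f\int_U k \;\leq\; \iint_Z\int_{B(z,r)}f\Big(\frac{x-z}{r}\Big)k(x)\dd x\,\frac{\dd z\dd r}{r^{n+1}} \;\leq\; \log9\int_{B_1}\!f\int_U k .
\]
To see this, fix $x\in U$ and substitute $z=x-ry$ with $y\in B_1$.
The pair $(z,r)$ belongs to $Z$ whenever $3r<d(x)<7r$, and only if $r<d(x)<9r$.
Since $\log9<3\log\frac73$ and $\fint_{B_1}g<\tau$, we arrive at
\[
 \mu(U)\leq3K\big(2\tau\,\mu(U)+C_1\,\mu(E)\big)=\tfrac12\,\mu(U)+3KC_1\,\mu(E).
\]
The lemma follows if we also require $\ve\leq1/(6KC_1)$.
\end{proof}

\subsection{Oscillation across scales}

We measure the oscillation of $w$ in a cube by testing its gradient.

\begin{definition}\label{de:bump}
A bump for a cube $R$ is a function $\omega\in C^2(\Rn)$ that vanishes outside $R$ and satisfies $|D^2\omega|\leq1/\ell(R)$.
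For $R\ssubset\Om$ we define
\[
 \beta(R):=\sup\left\{ \frac1{\mu(R)}\left|\int\nabla\omega\dd\mu\right| : \, \omega \text{ is a bump for } R \right\}.
\]
\end{definition}

A bump and its gradient vanish on $\partial R$, so
\begin{equation}\label{eq:bump}
 |\nabla\omega(x)|\leq\frac{\dist(x,\partial R)}{\ell(R)}\leq\frac12 \quad\text{and}\quad |\omega(x)|\leq\ell(R), \qquad x\in R .
\end{equation}

\begin{proposition}\label{pr:Carleson}
There is $C$, depending only on $n,p,s,K$, such that for every cube $Q\ssubset\Om$,
\[
 \sum_{R\in\D(Q)}\beta(R)^2\mu(R)\leq C\mu(Q).
\]
\end{proposition}
\begin{proof}
Choose a bump $\omega_R$ for each $R\in\D(Q)$, all but finitely many being zero, and let
\[
 b_R:=\frac1{\mu(R)}\int\nabla\omega_R\dd\mu .
\]
Then $|b_R|\leq\frac12$, and it is enough to bound $\sum|b_R|^2\mu(R)$ independently of this choice.
Let $\ve$ be as in Lemma \ref{le:width}.
Using a finite $\frac\ve8$-net of $\mS^{n-1}$, we sort the cubes according to the direction of $b_R$ and treat each class separately.
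We may thus assume that, for one $\xi\in\mS^{n-1}$,
\begin{equation}\label{eq:direction}
 \big|b_R-|b_R|\,\xi\big|\leq\frac\ve8\,|b_R| \qquad\text{for all } R\in\D(Q).
\end{equation}
Fix $T$, depending only on $n$ and $\ve$, such that
\begin{equation}\label{eq:T}
 T\geq\frac{8\sqrt n}{\ve} \quad\text{and}\quad \frac2T+\frac{512\sqrt n}{\ve^2T}\leq\frac\ve2 .
\end{equation}
For $P\in\D(Q)$, let $S_P:=\sum_{R\in\D(P)}|b_R|^2\chi_R$.
In the first three steps we fix $P$ and prove
\begin{equation}\label{eq:claim}
 \mu(\{x\in P: S_P(x)\leq2T\})\geq\frac\ve2\,\mu(P).
\end{equation}
All level sets are understood as subsets of $P$, and $d:=\dist(\cdot,\partial P)$.

\smallskip
\emph{Step 1: cubes at the boundary.}
Let $\mathcal I$ be the family of $R\in\D(P)$ with $\bar R\cap\partial P=\varnothing$.
Write $S_P=S'+S''$, where $S'$ collects the terms with $R\in\mathcal I$.
For $x\in R\in\D(P)$, we have $\ell(R)\leq d(x)$ if $R\in\mathcal I$, and $\ell(R)\geq d(x)$ otherwise.
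By \eqref{eq:bump}, $|\nabla\omega_R(x)|\leq d(x)/\ell(R)$.
Summing a geometric series, we get $\sum_{R\in\D(P)\setminus\mathcal I}|\nabla\omega_R|\leq2$, whence
\begin{equation}\label{eq:boundary}
 \int S''\dd\mu\leq\sum_{R\in\D(P)\setminus\mathcal I}|b_R|\,\mu(R)\leq2\mu(P).
\end{equation}

\emph{Step 2: construction of the width function.}
For $R\in\mathcal I$ define
\[
 X_R:=|b_R|\,(\nabla\omega_R-b_R\chi_R), \qquad \sigma_R:=\sum_{R\subsetneq R'\in\mathcal I}|b_{R'}|^2, \qquad Y_R:=\sum_{R\subsetneq R'\in\mathcal I}X_{R'} .
\]
Note that
\begin{equation}\label{eq:X}
 |X_R|\leq|b_R|\chi_R, \qquad \int X_R\dd\mu=0, \qquad X_R \text{ is } \frac{|b_R|}{\ell(R)}\text{-Lipschitz in } R .
\end{equation}
Call $R\in\mathcal I$ a \emph{stopping cube} if $\sigma_R\geq T$ or $\sup_R|Y_R|>\ve T/4$.
Let $\mathcal S$ consist of the cubes of $\mathcal I$ that are contained in no stopping cube, and consider the finite sums
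\[
 \omega:=\frac1T\sum_{R\in\mathcal S}|b_R|\,\omega_R, \qquad \sigma:=\sum_{R\in\mathcal S}|b_R|^2\chi_R, \qquad Y:=\sum_{R\in\mathcal S}X_R .
\]
Given $x\in P$, let $R$ be the smallest cube of $\mathcal S$ with $x\in R$ and $b_R\neq0$; if there is none, $\sigma(x)$ and $Y(x)$ vanish.
Then $\sigma(x)=\sigma_R+|b_R|^2$ and $Y(x)=Y_R(x)+X_R(x)$.
As $R$ is not a stopping cube, we find that
\begin{equation}\label{eq:stopped}
 \sigma\leq T+1 \quad\text{and}\quad |Y|\leq\frac{\ve T}4+1 \quad\text{in } P .
\end{equation}
Now $T\nabla\omega=Y+\sum_{R\in\mathcal S}|b_R|\,b_R\chi_R$, so \eqref{eq:direction} and \eqref{eq:stopped} imply
\[
 \Big|\nabla\omega-\frac\sigma T\,\xi\Big|\leq\frac{|Y|}T+\frac{\ve\sigma}{8T}\leq\frac\ve2+\frac1T .
\]
Since $2/T\leq\ve/2$, it follows that $\dist(\nabla\omega,[0,\xi])\leq\ve$ in $P$, and that $|\nabla\omega-\xi|\leq\ve$ wherever $\sigma\geq T$.
Moreover, by \eqref{eq:bump},
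\[
 |\omega(x)|\leq\frac1T\sum_{x\in R\in\mathcal I}\ell(R)\leq\frac{2d(x)}T\leq\ve\,d(x).
\]
Lemma \ref{le:width}, applied in the interior of $P$, gives
\begin{equation}\label{eq:early}
 \mu(\{\sigma<T\})\geq\ve\,\mu(P).
\end{equation}

\emph{Step 3: the fluctuation $Y$ is small.}
By \eqref{eq:X}, any two cubes $R\subset R'$ of $\mathcal S$ satisfy
\[
 \left|\int X_R\cdot X_{R'}\dd\mu\right|\leq\sqrt n\,\frac{\ell(R)}{\ell(R')}\,|b_R|\,|b_{R'}|\,\mu(R),
\]
while $X_R\cdot X_{R'}=0$ for disjoint cubes.
We apply the inequality $\sum_{k\geq k'}2^{k'-k}c_kc_{k'}\leq2\sum_kc_k^2$ along the chain of cubes of $\mathcal S$ containing each point, and obtain
\begin{equation}\label{eq:variance}
 \int|Y|^2\dd\mu\leq4\sqrt n\int\sigma\dd\mu\leq8\sqrt n\,T\mu(P).
\end{equation}

Suppose that $\sigma(x)<T<S'(x)$.
Then $x$ lies in a stopping cube; let $R$ be the largest one containing it.
In $R$ we have $\sigma=\sigma_R$ and $Y=Y_R$.
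Since $\sigma_R<T$, necessarily $\sup_R|Y_R|>\ve T/4$.
By \eqref{eq:X} and \eqref{eq:T}, the oscillation of $Y_R$ in $R$ is at most $\sqrt n\leq\ve T/8$.
Thus $|Y(x)|>\ve T/8$.
We have shown that
\[
 \{\sigma<T\}\subset\{S_P\leq2T\}\cup\{S''>T\}\cup\{|Y|>\ve T/8\}.
\]
By Chebyshev's inequality, \eqref{eq:boundary}, \eqref{eq:variance} and \eqref{eq:T}, the last two sets have total measure at most $\frac\ve2\mu(P)$.
Together with \eqref{eq:early}, this proves \eqref{eq:claim}.

\smallskip
\emph{Step 4: iteration.}
We finish with the argument of John and Str\"omberg (see \cite{Stromberg79}).
The number
\[
 \Gamma:=\sup_{P\in\D(Q)}\frac1{\mu(P)}\int S_P\dd\mu
\]
is finite, because only finitely many $b_R$ are nonzero.
Given $P$, let $P_i$ be the maximal cubes of $\D(P)$ for which $\sum_{P_i\subset R\subset P}|b_R|^2>2T$.
They are disjoint, their union is $\{S_P>2T\}$, and $S_P\leq2T+\sum_iS_{P_i}$ in $P$.
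By \eqref{eq:claim},
\[
 \int S_P\dd\mu\leq2T\mu(P)+\Gamma\Big(1-\frac\ve2\Big)\mu(P).
\]
Hence $\Gamma\leq4T/\ve$.
As $\int S_Q\dd\mu=\sum_R|b_R|^2\mu(R)$, the proposition is proved.
\end{proof}

\section{Wavelets, maximal functions and Gehring's lemma}\label{se:tools}

We quote four known results.
Let $\M$ be the Hardy--Littlewood maximal operator over cubes, and $\D$ the standard grid of dyadic cubes of $\Rn$.
For $J\in\D$ with lower corner $x_J$ and a function $\Theta$, we write $\Theta_J(x):=\Theta((x-x_J)/\ell(J))$.

The first result is one half of the wavelet characterization of the Hardy space $H^1$; see \cite[Ch.\ 5]{Meyer92}.
We state it for tensor products of compactly supported wavelets of class $C^2$.
Each of them has a one-dimensional factor with zero mean, and so is a partial derivative of a function in $C^2_c(\Rn)$.

\begin{proposition}\label{pr:wavelets}
There are functions $\Theta^e$, $1\leq e<2^n$, each of them a first-order partial derivative of some $\theta^e\in C^2_c(\Rn)$, such that every $f\in C_c^\infty(\Rn)$ with zero integral satisfies
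\[
 \int_{\Rn}\sup_{t>0}|\rho_t*f|\dd x\lesssim\int_{\Rn}\Big(\sum_{J\in\D}\frac{c_J^2}{|J|^2}\,\chi_J\Big)^{1/2}\dd x, \qquad c_J:=\max_e\left|\int f\,\Theta^e_J\dd x\right| .
\]
\end{proposition}

The second concerns the $3^n$ shifted dyadic grids
\[
 \D^\alpha:=\left\{2^{-k}\big([0,1)^n+j+(-1)^k\alpha\big): \, k\in\mathbb Z, \ j\in\mathbb Z^n\right\}, \qquad \alpha\in\{0,\tfrac13,\tfrac23\}^n ;
\]
see \cite{HyLaPe13}.

\begin{lemma}\label{le:grids}
Every cube $P$ is contained in a cube $R\in\bigcup_\alpha\D^\alpha$ with $\ell(R)\leq6\,\ell(P)$.
\end{lemma}

The third is Stein's inequality \cite{Stein69}.

\begin{lemma}\label{le:Stein}
If $g\geq0$ is supported in a cube $P$ and $\fint_Pg\leq1$, then $\int_Pg\log^+g\lesssim\int_P\M g$.
\end{lemma}

The last is the version of Gehring's lemma due to Giaquinta and Modica; see \cite[Ch.\ V, Prop.\ 1.1]{Giaquinta83}.

\begin{lemma}\label{le:Gehring}
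There is $\vartheta>0$, depending only on $n$, with the following property.
Let $w\in L^1(\Om)$ be nonnegative, and assume that for some $b>1$ and all cubes $Q$ with $2Q\ssubset\Om$,
\begin{equation}\label{eq:reverse}
 \fint_Qw\dd x\leq\vartheta\fint_{2Q}w\dd x+b\left(\fint_{2Q}w^{1/2}\dd x\right)^2 .
\end{equation}
Then $w\in L^{1+\gamma}_{\mathrm{loc}}(\Om)$, where $\gamma>0$ depends only on $n$ and $b$.
\end{lemma}

\section{Higher integrability}\label{se:higher}

We now convert the Carleson estimate into a gain of integrability.
Stable weights are not assumed to be doubling, and for this reason we pass through an $L\log L$ bound.

\begin{proposition}\label{pr:weights}
There is $\gamma>0$, depending only on $n,p,s,K$, such that every $K$-stable weight in $\Om$ belongs to $L^{1+\gamma}_{\mathrm{loc}}(\Om)$.
\end{proposition}
\begin{proof}
We prove \eqref{eq:reverse} with $b$ depending only on $n,p,s,K$.
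This inequality passes to limits in $L^1(2Q)$, so by Lemma \ref{le:stable}\,\emph{b)} we may suppose that $w$ is smooth and positive.
We normalize so that $Q=[-\frac12,\frac12)^n$ and $\mu(2Q)=1$, where $\mu:=w\dd x$.

Fix a smooth $\zeta:\Rn\to[0,1]$, supported in $\frac32Q$ and equal to one in $Q$.
Put $g:=\zeta w$ and $f:=g-c\,\zeta$, where $c\in[0,1]$ is such that $\int f=0$.
The number
\[
 N:=\int_{2Q}\M g\dd x
\]
is finite.
Since $g\geq0$, we have $\M g\lesssim\sup_t\rho_t*g\leq1+\sup_t|\rho_t*f|$.
By Proposition \ref{pr:wavelets},
\begin{equation}\label{eq:N}
 N\lesssim1+\int_{\Rn}\Big(\sum_{J\in\D}\frac{c_J^2}{|J|^2}\,\chi_J\Big)^{1/2}\dd x .
\end{equation}
The last integral is monotone and subadditive in the sequence $(c_J)$, and is bounded by $\sum_Jc_J$.
So any part of the coefficients with bounded sum contributes only a constant.

Choose $L\geq1$ such that every $\theta^e_J$ is supported in $LJ$, and let $\ell_0:=1/(30L)$.
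If $\ell(J)>\ell_0$, then $c_J\lesssim1/\ell(J)$, because $\int f=0$ and $\|f\|_{L^1}\leq2$.
At each of these scales only a bounded number of the $c_J$ are nonzero.
Thus they have bounded sum.

The remaining nonzero coefficients belong to the family $\mathcal J$ of those $J\in\D$ with $\ell(J)\leq\ell_0$ and $LJ\cap\frac32Q\neq\varnothing$.
For $J\in\mathcal J$, Lemma \ref{le:grids} gives a cube $R_J\supset LJ$ of one of the shifted grids, with $\ell(R_J)\leq6L\,\ell(J)$.
Our choice of $\ell_0$ ensures that $R_J\subset2Q$.
Let $\zeta_J:=\inf_{R_J}\zeta$.
Since $\int\Theta^e_J=0$,
\[
 \int f\,\Theta^e_J\dd x=\zeta_J\int\Theta^e_J\dd\mu+\int(\zeta-\zeta_J)(w-c)\,\Theta^e_J\dd x .
\]
The function $\Theta^e_J$ is a partial derivative of $\ell(J)\,\theta^e_J$, which is a bounded multiple of a bump for $R_J$.
Therefore
\[
 c_J\lesssim\zeta_J\,\beta(R_J)\,\mu(R_J)+\ell(J)\big(\mu(R_J)+|J|\big).
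\]
At each scale the cubes $R_J$ have bounded overlap, so the second terms have bounded sum.
For the first terms we use that
\[
 \zeta_J\,\mu(R_J)\leq\int_{R_J}g\dd x\lesssim|J|\,\M g(x), \qquad x\in J .
\]
From \eqref{eq:N} and the Cauchy--Schwarz inequality we deduce
\begin{align*}
 N&\lesssim1+\int_{2Q}(\M g)^{1/2}\Big(\sum_{J\in\mathcal J}\beta(R_J)^2\,\frac{\mu(R_J)}{|J|}\,\chi_J\Big)^{1/2}\dd x \\
 &\leq1+N^{1/2}\Big(\sum_{J\in\mathcal J}\beta(R_J)^2\mu(R_J)\Big)^{1/2}.
\end{align*}
A given cube equals $R_J$ for a bounded number of $J$.
Applying Proposition \ref{pr:Carleson} to the maximal cubes of each $\D^\alpha$ contained in $2Q$, we see that the last sum is bounded.
Hence $N\lesssim1+N^{1/2}$, and so $N\lesssim1$.

Lemma \ref{le:Stein} now gives $\int_Qw\log^+w\leq C$, with $C$ depending only on $n,p,s,K$.
Splitting $Q$ according to whether $w>\lambda$, we obtain for every $\lambda>1$
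\[
 \int_Qw\dd x\leq\frac C{\log\lambda}+\lambda^{1/2}\int_Qw^{1/2}\dd x\leq\frac{C+1}{\log\lambda}+\lambda\log\lambda\left(\int_Qw^{1/2}\dd x\right)^2 .
\]
As $\fint_{2Q}w=2^{-n}$, the choice $\log\lambda=2^n(C+1)/\vartheta$ yields \eqref{eq:reverse}.
\end{proof}

Lemma \ref{le:stable}\,\emph{c)} and Proposition \ref{pr:weights} combine into the following statement.
It applies, in particular, to every finite-energy minimizer of $I(\cdot,\Om)$ with prescribed boundary values.

\begin{theorem}\label{th:higher}
Let $W$ satisfy (W), and let $u\in W^{1,p}(\Om,\Rm)$ satisfy $I(u,\Om)<\infty$ and \eqref{eq:quasimin}.
Then $W(u,Du)\in L^{1+\gamma}_{\mathrm{loc}}(\Om)$, where $\gamma>0$ depends only on $n,p,s,C_0$ and $K_0$.
\end{theorem}

For the next section it is essential that $\gamma$ does not depend on $\Lambda$.

\section{Approximating sequence}\label{se:sequence}

Here we show that a map of finite energy acquires any prescribed integrability after a modification on a small set.
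For maps $u,v\in W^{1,p}(\Om,\Rm)$ of finite energy, let
\[
 \Delta(u,v):=\int_{\{u\neq v\}}\big(1+W(u,Du)+W(v,Dv)\big)\dd x .
\]
Since $Du=Dv$ a.e.\ in $\{u=v\}$, the quantity $\Delta$ obeys the triangle inequality.
If $v_j\in u+W^{1,p}_0(\Om,\Rm)$ and $\Delta(u,v_j)\to0$, then $v_j\to u$ in $W^{1,p}$ and uniformly, and $W(v_j,Dv_j)\to W(u,Du)$ in $L^1$.

\begin{theorem}\label{th:truncation}
Let $W$ satisfy (W) and let $u\in W^{1,p}(\Om,\Rm)$ have $I(u,\Om)<\infty$.
For every open $\Om'\ssubset\Om$, every $t\in(1,\infty)$ and every $\delta>0$, there is $v\in u+W^{1,p}_0(\Om,\Rm)$ with
\[
 \Delta(u,v)<\delta \quad\text{and}\quad W(v,Dv)\in L^t(\Om').
\]
\end{theorem}

The theorem is obtained by iterating the next lemma.

\begin{lemma}\label{le:Ekeland}
There is $\gamma>0$, depending only on $n,p,s,C_0$, with the following property.
For $W$, $u$ and $\delta$ as in Theorem \ref{th:truncation}, there exists $v\in u+W^{1,p}_0(\Om,\Rm)$ with $\Delta(u,v)<\delta$ and $W(v,Dv)\in L^{1+\gamma}_{\mathrm{loc}}(\Om)$.
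\end{lemma}
\begin{proof}
Let $\mathcal X$ be the set of $v\in u+W^{1,p}_0(\Om,\Rm)$ with $I(v,\Om)\leq I(u,\Om)$, endowed with the distance $|\{v\neq v'\}|$.
A Cauchy sequence in $\mathcal X$ has a subsequence with $\sum_j|\{v_j\neq v_{j+1}\}|<\infty$.
This subsequence is eventually constant at almost every point, and its limit $v$ satisfies $|\{v_j\neq v\}|\to0$.
By (W) and Poincar\'e's inequality it is bounded in $W^{1,p}$, so $v\in u+W^{1,p}_0(\Om,\Rm)$.
The functions $W(v_j,Dv_j)$ and $W(v,Dv)$ agree a.e.\ in $\{v_j=v\}$, and Fatou's lemma gives $I(v,\Om)\leq\liminf_jI(v_j,\Om)$.
This shows that $\mathcal X$ is complete and that $I(\cdot,\Om)$ is lower semicontinuous on it.

For each $\Lambda>0$, Ekeland's principle \cite{Ekeland74} provides $v\in\mathcal X$ such that
\begin{align}
 &I(v,\Om)+\Lambda\,|\{v\neq u\}|\leq I(u,\Om), \label{eq:Ek1}\\
 &I(v,\Om)\leq I(v',\Om)+\Lambda\,|\{v\neq v'\}| \qquad\text{for all } v'\in\mathcal X . \label{eq:Ek2}
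\end{align}
Inequality \eqref{eq:Ek2} is trivially true for the remaining $v'\in u+W^{1,p}_0(\Om,\Rm)$.
Taking $v'=v\circ\Phi$, we see that $v$ satisfies \eqref{eq:quasimin} with $K_0=1$.
By Theorem \ref{th:higher}, $W(v,Dv)\in L^{1+\gamma}_{\mathrm{loc}}(\Om)$.

Let $E:=\{v\neq u\}$.
From \eqref{eq:Ek1} we get $|E|\leq I(u,\Om)/\Lambda$ and $I(v,E)\leq I(u,E)$.
Hence $\Delta(u,v)\leq|E|+2I(u,E)$, which is less than $\delta$ when $\Lambda$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:truncation}]
For every $r\in[1,t]$, the density $W+W^r$ satisfies (W) with $(p,st,C_0^t)$ in place of $(p,s,C_0)$.
Let $\gamma$ be the exponent of Lemma \ref{le:Ekeland} for these parameters.
Put $r_i:=(1+\gamma)^i$, and let $k$ be the first integer with $r_k\geq t$.
Choose open sets
\[
 \Om'=\Om_k\ssubset\Om_{k-1}\ssubset\cdots\ssubset\Om_0=\Om ,
\]
and let $v_0:=u$.
Suppose that $i<k$ and $W(v_i,Dv_i)\in L^{r_i}(\Om_i)$.
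We apply Lemma \ref{le:Ekeland} to $v_i$ in $\Om_i$, with the density $W+W^{r_i}$, and extend the resulting map by $v_i$ outside $\Om_i$.
This gives $v_{i+1}\in v_i+W^{1,p}_0(\Om,\Rm)$ with
\[
 \Delta(v_i,v_{i+1})<\delta/k \quad\text{and}\quad W(v_{i+1},Dv_{i+1})\in L^{r_{i+1}}(\Om_{i+1}).
\]
The map $v:=v_k$ has the required properties.
\end{proof}

By constraining the maps to take values in a graph, we see that the improvement can be achieved by a reparametrization alone.

\begin{corollary}\label{co:reparam}
Let $\Om$ be Lipschitz, $\Om'\ssubset\Om$ open and $u\in W^{1,p}(\Om,\Rm)$.
For every $s\in(p,\infty)$ there are continuous surjections $\Phi_j:\bar\Om\to\bar\Om$, equal to the identity on $\partial\Om$, such that $\Phi_j$ and $u\circ\Phi_j$ are of class $W^{1,s}$ in $\Om'$ and converge in $W^{1,p}(\Om)$ to $\id$ and $u$, respectively.
\end{corollary}
\begin{proof}
Apply Theorem \ref{th:truncation} with $t=s/p$ to the map $(\id,u):\Om\to\R^{n+m}$.
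As density take $|F|^p$ at the points of the graph of $u$ over $\bar\Om$, and $\infty$ elsewhere.
The approximating maps are continuous and the graph is compact, so they have the form $(\Phi_j,u\circ\Phi_j)$ with $\Phi_j(\bar\Om)\subset\bar\Om$.
Since $\Phi_j=\id$ on $\partial\Om$, the topological degree shows that $\Phi_j$ is onto.
\end{proof}

\section{Density}\label{se:density}

In this last section $\Om$ is a bounded Lipschitz domain, and $W$ is finite, continuous and satisfies (W).
We say that $u_j\to u$ \emph{in energy} if $u_j\to u$ in $W^{1,p}(\Om,\Rm)$ and $W(u_j,Du_j)\to W(u,Du)$ in $L^1(\Om)$.
This convergence comes from a metric, so successive approximations can be combined.

Using (W) with $G=|F|\,I_n$, we find that $W(y,F)\leq C(1+|F|^s)$ for $y$ in any bounded set.
By Vitali's theorem, convergence in $W^{1,s}(\Om,\Rm)$ implies convergence in energy.

\begin{theorem}\label{th:density}
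Let $W$ be finite and continuous and satisfy (W), and let $u\in W^{1,p}(\Om,\Rm)$ have $I(u,\Om)<\infty$.
\begin{enumerate}[a)]
\item There are $u_j\in C^\infty(\bar\Om,\Rm)$ with $u_j\to u$ in energy.
\item If $u_0:\Rn\to\Rm$ is Lipschitz and $u=u_0$ on $\partial\Om$, there are $u_j\in u_0+C_c^\infty(\Om,\Rm)$ with $u_j\to u$ in energy.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $s>p$.
Let $d:=\dist(\cdot,\Rn\setminus\Om)$.
Gluing the outward directions of the Lipschitz charts with a partition of unity, one obtains in the usual way a transversal field $X\in C_c^\infty(\Rn,\Rn)$ and a number $c>0$ with the following properties.
For small $\eta>0$, the maps $\Psi_{\pm\eta}:=\id\pm\eta X$ are diffeomorphisms, $\Psi_{-\eta}(\bar\Om)\subset\Om$, and $\Psi_\eta(x)\notin\Om$ whenever $d(x)\leq c\eta$.
Note that $f\circ\Psi_{\pm\eta}\to f$ in $L^r$ as $\eta\to0$, for every $f\in L^r(\Rn)$ with $1\leq r<\infty$.

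\emph{a)}
We have $u\circ\Psi_{-\eta}\to u$ in $W^{1,p}(\Om,\Rm)$.
By (W), the energy density of $u\circ\Psi_{-\eta}$ is at most a constant times $W(u,Du)\circ\Psi_{-\eta}$, so it is equiintegrable.
Thus the convergence holds in energy.
We may therefore assume that $u$ is defined, with finite energy, in a neighbourhood of $\bar\Om$.
Theorem \ref{th:truncation} with $t=s/p$ approximates $u$ in energy by maps of class $W^{1,s}$ in a smaller neighbourhood of $\bar\Om$.
These can be mollified.

\emph{b)}
Extend $u$ by $u_0$ outside $\Om$.
As before, $u\circ\Psi_\eta\to u$ in energy.
Let $\zeta_\eta:\Om\to[0,1]$ be Lipschitz, with $\zeta_\eta=1$ in $\{d\leq c\eta/2\}$, $\zeta_\eta=0$ in $\{d\geq c\eta\}$ and $|\nabla\zeta_\eta|\leq2/(c\eta)$.
Define
\[
 u^\eta:=u\circ\Psi_\eta+\zeta_\eta\,(u_0-u_0\circ\Psi_\eta).
\]
In the strip $\{0<d\leq c\eta\}$ we have $u\circ\Psi_\eta=u_0\circ\Psi_\eta$ and $|u_0-u_0\circ\Psi_\eta|\leq C\eta$, so $u^\eta$ and $Du^\eta$ are bounded there uniformly in $\eta$.
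Hence $u^\eta\to u$ in energy, and $u^\eta=u_0$ near $\partial\Om$.
We may thus assume that $u=u_0$ in $\{d<3\delta\}$ for some $\delta>0$.

For $(x,y)\in\Rn\times\Rm$ and a matrix $\binom EF\in\R^{(n+m)\times n}$, set
\[
 \tilde W\Big((x,y),\tbinom EF\Big):=W(y,F)+\big|\tbinom EF\big|^p+\chi_{\{d<3\delta\}}(x)\,|F|^s .
\]
This density satisfies (W), and $(\id,u)$ has finite energy for it.
Apply Theorem \ref{th:truncation} with $\Om'=\{d>\delta\}$ and $t=s/p$.
We obtain maps $(\Phi_j,v_j)$ of finite $\tilde W$-energy such that $v_j=u_0$ on $\partial\Om$, $Dv_j\in L^s(\Om')$, $v_j\to u$ in energy and $\Phi_j\to\id$ uniformly.
For large $j$ we have $d\circ\Phi_j<3\delta$ in $\Om\cap\{d<2\delta\}$, and the last term of $\tilde W$ shows that $Dv_j$ is in $L^s$ there too.
So $v_j\in u_0+W^{1,s}_0(\Om,\Rm)$, and $v_j$ is a limit in $W^{1,s}$ of maps in $u_0+C_c^\infty(\Om,\Rm)$.
\end{proof}

We can now answer the question raised in the introduction.

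\begin{theorem}\label{th:minors}
Let $p>n$, and let $p_k\in[1,\infty)$ for $2\leq k\leq\min\{m,n\}$.
Assume that $u\in W^{1,p}(\Om,\Rm)$ and $M_k(Du)\in L^{p_k}(\Om)$ for all $k$.
Then there are $u_j\in C^\infty(\bar\Om,\Rm)$ such that
\[
 u_j\to u \ \text{ in } W^{1,p}(\Om,\Rm) \qquad\text{and}\qquad M_k(Du_j)\to M_k(Du) \ \text{ in } L^{p_k}(\Om) \quad\text{for all } k .
\]
If $u$ agrees on $\partial\Om$ with a Lipschitz map $u_0$, the $u_j$ can instead be taken in $u_0+C_c^\infty(\Om,\Rm)$.
In particular, smooth maps are dense in $\A_{p,q}(\Om)$ for all $p>n$ and $1\leq q<\infty$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:density} to
\[
 W(F):=|F|^p+\sum_{k:\ kp_k>p}|M_k(F)|^{p_k},
\]
with $s$ the largest of $p$ and the numbers $kp_k$.
For every $k$ we have $|M_k(F)|^{p_k}\leq1+W(F)$.
The minors of $Du_j$ converge in measure, so Vitali's theorem gives their convergence in $L^{p_k}$.
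\end{proof}

Taking all $p_k$ equal to $p$, we find that for $p>n$ the space of Cartesian maps of \cite{GiMoSo89,GiMoSo98} coincides with both the weak and the strong closure of the smooth maps.

\begin{corollary}\label{co:Lavrentiev}
Let $W$ be as in Theorem \ref{th:density}, and let $f:\Om\times\Rm\times\Rmn\to\R$ be a Carath\'eodory function such that, for some $C>0$,
\[
 \frac1C\,W(y,F)-C\leq f(x,y,F)\leq C\,\big(W(y,F)+1\big).
\]
Then, for every Lipschitz $u_0$, the functional $\int_\Om f(x,u,Du)\dd x$ has the same infimum over $u_0+W^{1,1}_0(\Om,\Rm)$ as over $u_0+C_c^\infty(\Om,\Rm)$.
\end{corollary}
\begin{proof}
If the functional is finite at $u$, then $I(u,\Om)<\infty$ and $u\in W^{1,p}(\Om,\Rm)$.
Along the sequence of Theorem \ref{th:density}\,\emph{b)}, the integrands converge in measure and are equiintegrable.
\end{proof}

This covers \eqref{eq:model} for all $p>3$ and $q,r\geq1$.

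We close by examining the restriction $p>n$.
For $n-1<p<n$, Theorem \ref{th:minors} fails for the cavitating map $x/|x|$, as is classical (see \cite{BaMu84}).
Its determinant vanishes a.e., whereas smooth approximations converge uniformly on almost every sphere, along a subsequence, and hence cover almost the whole unit ball.
This map does not belong to $\A_{p,q}$ when $q\geq\frac n{n-1}$.
The next example shows that ruling out cavitation in this way is not enough.
The use of the Hopf invariant for maps of low rank follows Haj{\l}asz, Schikorra and Tyson \cite{HaScTy14}.

\begin{proposition}\label{pr:Hopf}
Let $n=4$, $3\leq p<4$ and $\frac{12}7\leq q<\infty$.
Let $\mathfrak h:\mS^3\to\mS^2\subset\R^3$ be the Hopf map, and $u(x):=(\mathfrak h(x/|x|),0)$.
Then $u\in\A_{p,q}(B_1)$, but there are no $u_j\in C^\infty(\bar B_1,\R^4)$ with $u_j\to u$ in $W^{1,p}$ and $\cof Du_j\to\cof Du$ in $L^q$.
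\end{proposition}
\begin{proof}
We have $|Du(x)|\leq C/|x|$ and $Du$ has rank two, so $u\in W^{1,p}$ and $\cof Du=0$.
Suppose that the $u_j$ exist, and let $v_j$ and $v$ consist of the first three components of $u_j$ and $u$.
Take a smooth compactly supported $2$-form $\varpi$ on $\R^3$ that restricts to the area form of $\mS^2$.
Put $\alpha_j:=v_j^*\varpi$ and $\alpha:=v^*\varpi$.
Then
\[
 \alpha_j\to\alpha \ \text{ in } L^{3/2}, \qquad \mathrm d\alpha_j\to0 \ \text{ in } L^{12/7}, \qquad \alpha_j\wedge\alpha_j=0 .
\]
The homotopy operator $\mathcal T$ of Iwaniec and Lutoborski \cite{IwLu93} on $B_1$ is bounded from $L^r$ to $W^{1,r}$ for $1<r<\infty$, preserves smoothness, and satisfies $\mathrm d\mathcal T+\mathcal T\mathrm d=\id$ on forms of positive degree.
Thus $\eta_j:=\mathcal T\alpha_j$ converges to $\eta:=\mathcal T\alpha$ in $W^{1,3/2}\subset L^{12/5}$, and $\kappa_j:=\mathcal T\mathrm d\alpha_j$ tends to zero in $W^{1,12/7}\subset L^3$.
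Since $\mathrm d\eta_j=\alpha_j-\kappa_j$,
\[
 \mathrm d(\eta_j\wedge\alpha_j)=-\kappa_j\wedge\alpha_j-\eta_j\wedge\mathrm d\alpha_j\to0 \quad\text{in } L^1(B_1).
\]
By Stokes' theorem, $\int_S\eta_j\wedge\alpha_j\to0$ for each sphere $S=\partial B(0,r)$ with $r<1$.
Along a subsequence, for a.e.\ $r$ we have $\eta_j\to\eta$ in $W^{1,3/2}(S)\subset L^3(S)$, as well as $\alpha_j\to\alpha$ and $\kappa_j\to0$ in $L^{3/2}(S)$.
Hence $\mathrm d\eta=\alpha$ on $S$ and $\int_S\eta\wedge\alpha=0$.
On $S$ the form $\alpha$ is smooth and exact, so this integral does not depend on the primitive $\eta$.
By Whitehead's formula it is a nonzero multiple of the Hopf invariant of $\mathfrak h$, which is a contradiction.
\end{proof}

\end{document}
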